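\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate[0]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
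\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title[Perfect random walks on the torus]{Perfect random walks on the torus and optimal moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantitative equidistribution for linear random walks on the torus when the Zariski closure of the acting group has a perfect identity component and the steps have a finite first moment. No weaker moment condition suffices. For semisimple groups, we also show that every stationary measure is invariant, with no moment condition at all.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on $\GL_d(\Z)$, and let $g_1,g_2,\dots$ be independent matrices of law $\mu$. Given $x\in\T^d=\R^d/\Z^d$, we are interested in the law $\nu_n=\mu^{*n}*\delta_x$ of $g_n\cdots g_1x$. We write $\Gamma$ for the group generated by $\supp\mu$, $G$ for its Zariski closure in $\GL_d(\R)$, $G^\circ$ for the Zariski identity component of $G$, and $\Gamma^\circ=\Gamma\cap G^\circ$.

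For strongly irreducible and proximal actions, Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} proved that $\nu_n$ approaches the Haar measure at a rate governed by the rational approximations of $x$. He and de Saxc\'e removed proximality \cite{HS19}, and then treated all semisimple groups \cite[Theorem~1.1]{HS}. Affine walks with strongly irreducible linear part were handled by He, Lakrec and Lindenstrauss \cite{HLL,HLL2}. All these results require at least an exponential moment. On the qualitative side, the theory of Benoist and Quint \cite{BQ} was extended to a finite first moment by Eskin and Lindenstrauss \cite{EL}, who classify the stationary measures of uniformly expanding walks, and by B\'enard and de Saxc\'e \cite{BS}, who obtain convergence of Ces\`aro averages for semisimple groups without compact factors. B\'enard \cite{Be} removed the averaging for aperiodic walks.

In this article we weaken both hypotheses of \cite[Theorem~1.1]{HS}. The group $G^\circ$ need only be \emph{perfect}, that is, equal to its derived group, so that $\R^d$ need not be completely reducible. The exponential moment is replaced by a first moment, which turns out to be the exact threshold.

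\bigskip

The statement requires some notation. We say that $\mu$ has a finite \emph{moment of order} $p$ if $\int(\log\norm g)^p\dd\mu<\infty$, and a finite \emph{exponential moment} if $\int\norm g^c\dd\mu<\infty$ for some $c>0$. A sequence $\tau_m\geq0$ is called \emph{negligible} if it tends to zero and, in addition,
\begin{itemize}
\item $\tau_m=O(m^{1-p})$ whenever $\mu$ has a finite moment of order $p>1$;
\item $\tau_m=O(e^{-cm})$ for some $c>0$ if $\mu$ has a finite exponential moment.
\end{itemize}
Assume that $G^\circ$ is perfect and that $\mu$ has a finite first moment. The \emph{exponent} $\lambda(S)$ of a simple $G^\circ$-module $S$ is the top Lyapunov exponent of $\mu$ on the induced $G$-module. By Furstenberg's theorem \cite{F63}, $\lambda(S)\geq0$, with equality exactly when $G^\circ$ acts on $S$ through a compact group. Let $\lambda_1>\dots>\lambda_r>0$ be the positive exponents of the simple subquotients of $\R^d$. To an integer row vector $b$ we attach the rational $G^\circ$-submodule
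\[
W(b)=\{v\in\R^d : bgv=bv\ \text{ for all } g\in G^\circ\}.
\]
For $1\leq i\leq r$, let $W_i(b)\supset W(b)$ be the largest $G^\circ$-submodule such that all simple subquotients of $W_i(b)/W(b)$ have exponent less than $\lambda_i$.

\begin{thm}[Quantitative equidistribution]\label{main}
Assume that $\mu$ has a finite first moment and that $G^\circ$ is perfect. For every $\lambda\in(0,1)$ there exist $C>0$ and a negligible sequence $(\tau_m)$ with the following property. Let $x\in\R^d$, $a\in\Z^d\setminus\{0\}$ and $n\geq m\geq C\log(2\norm a)$, and suppose that
\[
\abs{\widehat{\nu_n}(a)}\geq\tau_m .
\]
Then there exist $\gamma\in\Gamma$ and an integer $1\leq q\leq e^m$ such that, with $W=W(a\gamma)$ and $W_i=W_i(a\gamma)$:
\begin{enumerate}
\item for every $g\in\Gamma^\circ$, some $v\in gx-x+\frac1q\Z^d$ satisfies
\[
d(v,W)\leq\norm ge^{(1-\lambda)n}\quad\text{and}\quad d(v,W_i)\leq\norm ge^{-\lambda\lambda_in}\quad(1\leq i\leq r);
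\]
\item if every amenable algebraic quotient of $G^\circ$ is compact, some $v\in x+\frac1q\Z^d$ satisfies
\[
d(v,W)\leq e^m\quad\text{and}\quad d(v,W_i)\leq e^{-\lambda\lambda_in}\quad(1\leq i\leq r).
\]
\end{enumerate}
\end{thm}

\begin{remark}
The hypothesis of (ii) holds for all semisimple groups, and for all perfect groups whose Levi subgroups have no compact factor. It makes $G^\circ$ act on $W_r/W$ through a compact group, so (ii) places $x$ exponentially close to a proper closed invariant set. With an exponential moment, a coefficient of size $t<\frac12$ allows $m\asymp\log\frac{\norm a}{t}$. For semisimple $G$ this gives back \cite[Theorem~1.1]{HS}.
\end{remark}

\begin{example}
Let $G=(\SL_k\times\SL_l)\ltimes M_{k,l}$ be the block triangular subgroup of $\SL_{k+l}$, with $k,l\geq2$. Its only proper nonzero submodule is $\R^k$. If $a$ does not vanish on $\R^k$, then $W=0$, and a large coefficient forces $x$ to be exponentially close to a rational point of small denominator. If $\R^k$ has a smaller exponent than the quotient $\R^l$, then $W_1=\R^k$ and $W_2=0$.
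\end{example}

The qualitative statement holds in the same form for all perfect groups.

\begin{thm}[Qualitative equidistribution]\label{qual}
Assume that $\mu$ has a finite first moment and that $G^\circ$ is perfect. For every $x\in\T^d$, the averages $\frac1n\sum_{k<n}\nu_k$ converge to a $\Gamma$-invariant measure depending only on $\Gamma$ and $x$. The sequence $\nu_n$ converges to the Haar measure if and only if $\Gamma x$ is dense.
\end{thm}

In particular, every $\mu$-stationary probability measure is then $\Gamma$-invariant. Furstenberg \cite{F98} called this property \emph{stiffness}, and suggested that it holds for every $\mu$ generating $\SL_d(\Z)$. The works quoted above prove it under moment assumptions. None is needed.

\begin{thm}[Stiffness]\label{stiff}
Let $\mu$ be any probability measure on $\GL_d(\Z)$ such that $G^\circ$ is semisimple. Then every $\mu$-stationary probability measure on $\T^d$ is $\Gamma$-invariant.
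\end{thm}

Finally, the moment condition, the polynomial rate and the semisimplicity in Theorem~\ref{stiff} cannot be relaxed. Let $\vartheta=\frac{1+\sqrt5}2$. The point $x=(\vartheta,0)$ is badly approximable and its $\SL_2(\Z)$-orbit is dense.

\begin{prop}[Optimality]\label{sharp}
Let $x=(\vartheta,0)\in\T^2$.
\begin{enumerate}
\item For every function $\psi\geq0$ with $\psi(t)=o(t)$ at infinity, there is a symmetric $\mu$ generating $\SL_2(\Z)$, with $\int\psi(\log\norm g)\dd\mu<\infty$, such that $\nu_n$ does not converge to the Haar measure, even on average.
\item For every $p>1$, there is a symmetric $\mu$ generating $\SL_2(\Z)$, with a finite moment of order $p$, such that $\max_{0<\norm a\leq n^p}\abs{\widehat{\nu_n}(a)}\gg n^{1-p}(\log n)^{-2}$ for infinitely many $n$.
\item Some $\mu$ generating $\SL_2(\Z)\ltimes\Z^2\subset\SL_3(\Z)$ has a stationary probability measure on $\T^3$ that is not invariant.
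\end{enumerate}
\end{prop}

\subsection{Outline of the proof}
The general plan is that of \cite{BFLM,HS19,HS}: sum-product gives Fourier decay for the law of the matrices, and arithmetic then locates the starting point. We also take from \cite{HS19,HS} the idea of rescaling the walk in the algebra that it generates, and that of deducing non-concentration from expansion modulo primes.

Without semisimplicity, the rescaled walk lives in the graded algebra of a chain of ideals. This algebra may have a radical and no unit. Section~\ref{s:decay} proves Fourier decay in all such algebras, and Section~\ref{s:nc} verifies the hypotheses after discarding a negligible set of trajectories. In Section~\ref{s:spec} we deduce that the large spectrum of the walk is covered by very few boxes. Section~\ref{s:rat} turns this into a rational approximation at each time, and compares consecutive times along one trajectory. This comparison replaces the drift function of \cite{HS} and needs only a first moment. Theorem~\ref{stiff} and Proposition~\ref{sharp} are proved in Section~\ref{s:heavy}.

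\subsection{Concluding remarks}
When $G^\circ$ has a non-compact amenable quotient, our quantitative conclusion is only the weaker statement (i). Without an exponential moment, the bound on $q$ depends on the tail of $\mu$, and we do not obtain one polynomial in $\norm a/t$. We prove nothing for non-perfect groups, where Theorem~\ref{qual} already fails for a single hyperbolic matrix.

\subsection{Notation}
We write $\chi(t)=e^{2i\pi t}$ and $\hat\eta(f)=\int\chi(f(y))\dd\eta(y)$ for a linear form $f$. The symbols $*$, $\boxplus$, $\boxminus$ denote the images of a product measure under multiplication, addition and subtraction. Algebras are real, associative and finite-dimensional. The number of $\delta$-balls needed to cover $A$ is $\Nc(A,\delta)$, and $\norm\sigma_{2,\delta}$ is the $L^2$ norm of the convolution of $\sigma$ with the uniform probability measure on $B(0,\delta)$. The constants $C,c>0$ may change from line to line.

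\section{$L^2$-flattening and Fourier decay in idempotent algebras}\label{s:decay}

\begin{definition}
Let $K\geq2$ and $\kappa,\delta\in(0,1]$. A measure $\eta$ of mass at most $1$ on a Euclidean space is \emph{$(K,\kappa)$-diffuse at scale $\delta$} if it is supported in $B(0,K)$ and
\[
\eta\{y:\abs{\zeta(y)-t}\leq\rho\}\leq K\rho^\kappa
\]
for all unit linear forms $\zeta$, all $t\in\R$ and all $\rho\geq\delta$.
\end{definition}

This property passes to smaller measures, to averages and to larger scales. Up to replacing $K$ by $K^{O(1)}$, it survives three further operations: additive convolution with a measure on $B(0,K)$ of mass at most $1$; taking the image by a linear map that has a right inverse, both of norm at most $K$; and replacing $\delta$ by $\delta/K$.

The goal of this section is the following extension of \cite{Bo} and \cite[Theorem~2.1]{HS}, which concern $\R$ and semisimple algebras respectively.

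\begin{thm}\label{decay}
Let $\A\neq0$ be an algebra with $\A^2=\A$, and let $\kappa\in(0,1]$. There exist $s\geq1$ and $C,c>0$ such that, if $\eta_1,\dots,\eta_s$ are $(K,\kappa)$-diffuse on $\A$ at scale $\delta$, then
\[
\abs{(\eta_s*\dots*\eta_1)^\wedge(\xi)}\leq K^C\norm\xi^{-c}\qquad\text{for all }\xi\in\A^*\text{ with }0<\norm\xi\leq\delta^{-1}.
\]
\end{thm}

\subsection{Polynomials in diffuse variables}

\begin{lem}\label{poly}
Let $\eta,\eta_1,\dots,\eta_k$ be $(K,\kappa)$-diffuse at scale $\delta$, and let $\rho\in[\delta,1]$.
\begin{enumerate}
\item If $T$ is a $k$-linear form of norm $1$, then $\eta_1\otimes\dots\otimes\eta_k\{\abs T\leq\rho\}\leq kK\rho^{\kappa/k}$.
\item If $P\neq0$ is a homogeneous polynomial of degree $k$, then
\[
(\eta\boxminus\eta)^{\boxplus k}\{\abs P\leq\rho\}\ll_PK\rho^{\kappa/(k2^k)}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Outside a set of $y_1$ of measure $K\rho^{\kappa/k}$, the form $T(y_1,\cdot,\dots,\cdot)$ has norm greater than $\rho^{1/k}$. Repeating this for each variable gives (i).

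For (ii) we use decoupling, as in \cite{CTV}. Let $w$ be the measure to be bounded, and let $z_j^0,z_j^1$, $1\leq j\leq k$, be independent with law $\eta\boxminus\eta$. By $k$ applications of the Cauchy--Schwarz inequality, the event that $\abs P\leq\rho$ at all the $2^k$ points $z_1^{i_1}+\dots+z_k^{i_k}$ has measure at least $w^{2^k}$. The alternating sum of these values is the polarization of $P$ evaluated at $(z_j^1-z_j^0)_j$, to which (i) applies.
\end{proof}

\subsection{Flattening}
We quote two results. The first is a consequence of the Balog--Szemer\'edi--Gowers lemma, and the second is the sum-product input.

\smallskip\noindent\textbf{(A)} \cite[Lemmas~2.6 and 2.7]{HS}. \emph{Let $U$ be a Euclidean space and $\delta$ be small. Let $\eta$ be a probability measure on $\GL(U)$ supported on $\{\norm g+\norm{g^{-1}}\leq\delta^{-\eps}\}$, and $\sigma$ a probability measure on $U$ that is $(\delta^{-\eps},\kappa)$-diffuse at scale $\delta$. If $\norm{\eta*\sigma\boxminus\eta*\sigma}_{2,\delta}>\delta^\eps\norm\sigma_{2,\delta}$, there are $A\subset U$ and $g_1\in\supp\eta$ such that:
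$\Nc(A,\delta)\leq\delta^{-\dim U-O(\eps)}\norm\sigma_{2,\delta}^{-2}$;
the uniform measure on a maximal $\delta$-separated subset of $A$ is $(\delta^{-O(\eps)},\kappa)$-diffuse at scale $\delta$; and
$\Nc(A-gg_1^{-1}A,\delta)\leq\delta^{-O(\eps)}\Nc(A,\delta)$ for a set of $g$ of $\eta$-measure at least $\delta^{O(\eps)}$.}

\smallskip\noindent\textbf{(B)} \cite[Theorem~2.3]{HS18}. \emph{Let $H$ be a connected Lie group and $U$ a finite-dimensional $H$-module, not necessarily semisimple. There is a neighbourhood $\Omega$ of $1$ in $H$ such that, given $\eps_0,\kappa>0$, the following holds for some $s\geq1$, some $\eps>0$ and all small $\delta$. Let $A_0\subset\Omega$ and $X\subset B_U(0,1)$. Suppose that the image of $A_0$ in each Jordan--H\"older factor of $U$ has $\rho$-covering number at least $\delta^\eps\rho^{-\kappa}$ for all $\rho\geq\delta$; that $A_0$ is not within $\delta^\eps$ of the identity component of the stabilizer of any subspace which is not a submodule; and that $X$ is not within $\delta^\eps$ of any proper submodule. Then every point of $B_U(0,\delta^{\eps_0})$ is within $\delta$ of a combination by sums, differences and products of at most $s$ elements of $A_0$ and $X$.}

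\begin{lem}\label{flat}
Let $\B$ be an algebra with unit and $\kappa\in(0,1]$. There is $\eps>0$ such that the following holds for small $\delta$. Let $\eta,\sigma$ be probability measures on $\B$ that are $(\delta^{-\eps},\kappa)$-diffuse at scale $\delta$, with $\norm{y^{-1}}\leq\delta^{-\eps}$ on $\supp\eta$. If $\norm\sigma_{2,\delta}^2\geq\delta^{-\kappa/2}$, then
\[
\norm{\eta*\sigma\boxminus\eta*\sigma}_{2,\delta}\leq\delta^\eps\norm\sigma_{2,\delta}.
\]
\end{lem}
\begin{proof}
Suppose not, and let $A,g_1$ be given by (A). With $D=\dim\B$, we have $N:=\Nc(A,\delta)\leq\delta^{-D+\kappa/3}$. Put
\[
R(M)=\{y\in\B:\norm y\leq M,\ \Nc(A+yA,\delta)\leq MN\}.
\]
For some $M=\delta^{-O(\eps)}$, the set $R(M)$ contains a set $Y$ of elements $-gg_1^{-1}$ that has mass at least $\delta^{O(\eps)}$ for a $(\delta^{-O(\eps)},\kappa)$-diffuse measure. These elements are $\delta^{-O(\eps)}$-bi-Lipschitz. The Pl\"unnecke--Ruzsa inequalities therefore give $1\in R(M^{O(1)})$. Together with Ruzsa's covering lemma, they also show that for $M'\geq M$, sums, differences, products and $\delta$-perturbations of elements of $R(M')$ lie in $R(M'^{O(1)})$; compare the proof of \cite[Theorem~2.2]{HS}.

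We apply (B) to the identity component of $\B^\times$ acting on $\B$, with $X=\{1\}$ and $\eps_0=\kappa/(12D)$. By the pigeonhole principle, for some $y\in Y$ the set $A_0=(1+Y-y)\cap\Omega$ still has mass at least $\delta^{O(\eps)}$ for a diffuse measure. The action on a Jordan--H\"older factor is a nonzero linear map on $\B$. The stabilizer of a subspace that is not a left ideal lies in a hyperplane. Finally, $1$ is at distance $\gg1$ from all proper left ideals. So the hypotheses hold, with $O(\eps/\kappa)$ in place of $\eps$. Hence the scalars in $[0,\delta^{\eps_0}]$ belong to $R(\delta^{-O(\eps)})$, and
\[
\Nc(A+t_1A+\dots+t_DA,\delta)\leq\delta^{-O(\eps)}N\qquad\text{for all }t\in[0,\delta^{\eps_0}]^D.
\]

Choose $t$ uniformly in this cube, and $a_i,a_i'$, $0\leq i\leq D$, independently and uniformly in a maximal $\delta$-separated subset of $A$. By Cauchy--Schwarz, the event
\[
\Bigl\lVert a_0-a_0'+\sum_{i\geq1}t_i(a_i-a_i')\Bigr\rVert\leq2\delta
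\]
has probability at least $\delta^{O(\eps)}/N$. Let $w=\abs{\det(a_i-a_i')_{i\geq1}}$. By Lemma~\ref{poly}, $w\leq\delta^{\kappa/6}$ has probability at most $\delta^{\kappa^2/(6D)-O(\eps)}$, and given the other variables only $O(1)$ values of $a_0$ realize the event. If $w>\delta^{\kappa/6}$, the event has probability $\ll\delta^{D(1-\eps_0)-\kappa/6}\leq\delta^{\kappa/12}/N$ in $t$. This is a contradiction for small $\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{decay}}
We may take $\delta=\norm\xi^{-1}$. The bound is trivial unless $\delta$ is small and $K$ is at most a small power of $\delta^{-1}$.

\smallskip\noindent\underline{First case: $\A=\B$ has a unit and $\norm{y^{-1}}\leq K$ on all supports.}
Either one of the measures has mass less than a small power of $\delta$, and we are done, or we may normalize them to be probability measures. Define
\[
\sigma_1=\eta_1,\qquad\sigma_{j+1}=\eta_{j+1}*\sigma_j\boxminus\eta_{j+1}*\sigma_j .
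\]
Write $\xi y$ for the form $z\mapsto\xi(yz)$. Then $\hat\sigma_{j+1}(\xi)=\abs{\int\hat\sigma_j(\xi y)\dd\eta_{j+1}(y)}^2\geq0$, so by induction and Jensen's inequality
\[
\abs{(\eta_j*\dots*\eta_1)^\wedge}^{2^{j-1}}\leq\abs{\hat\sigma_j}.
\]
Each $\sigma_j$ is $(K^{O_j(1)},\kappa)$-diffuse, and $\norm{\sigma_1}_{2,\delta}^2\ll\delta^{-D}$ where $D=\dim\B$. By Lemma~\ref{flat}, if $s$ is large in terms of $\B$ and $\kappa$, some $j<s$ satisfies $\norm{\sigma_j}_{2,\delta}^2\leq\delta^{-\kappa/2}$.

Let $\eta=\eta_s*\dots*\eta_{j+1}$, which is $(K^{O(1)},\kappa)$-diffuse. It suffices to bound $\int\abs{\hat\sigma_j(\xi y)}\dd\eta(y)$. By Plancherel's formula, the integral of $\abs{\hat\sigma_j}^2$ over a ball $B(0,K^{O(1)}/\delta)$ is at most $K^{O(1)}\delta^{-\kappa/2}$. Since $\hat\sigma_j$ is $K^{O(1)}$-Lipschitz, the part of this ball where $\abs{\hat\sigma_j}\geq u$ is covered by $K^{O(1)}u^{-D-2}\delta^{-\kappa/2}$ unit balls. The form $\xi y$ takes the value $\xi(y)$ at $1$, so it lies in a given unit ball with probability at most $K^{O(1)}\delta^\kappa$. The integral is thus at most $u+K^{O(1)}u^{-D-2}\delta^{\kappa/2}$, and we take for $u$ a small power of $\delta$.

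\smallskip\noindent\underline{General case.}
Let $J$ be the radical of $\A$, let $\ee$ be an idempotent lifting the unit of $\A/J$, and put $\B=\ee\A\ee$. The algebra $\A/\A\ee\A$ is nilpotent and equal to its square, so $\A=\A\ee\A$. Let $P(y)$ be the determinant of multiplication by $\ee y\ee$ on $\B$. It is a homogeneous polynomial of degree $D=\dim\B$. It depends only on $y$ modulo $J$, and hence is multiplicative.

Let $N=\dim\A+1$. We claim that a product $S$ of $N$ elements of $\A$, with $P(S)\neq0$, factors as
\begin{equation}\label{factor}
S=LR,\qquad L=S\ee(\ee S\ee)^{-1},\quad R=\ee S,
\end{equation}
the inverse being taken in $\B$. Consider the faithful module $U=\R\oplus\A$, whose length is at most $N$. On each simple subquotient, either $\A$ acts by zero or $\ee$ acts as the identity. For a submodule $U'$ one has $\rk_U(S_1S_2)\leq\rk_{U'}(S_1)+\rk_{U/U'}(S_2)$. Induction on the length gives $\rk_US\leq\rk_U\ee$. So the Schur complement of the invertible block $\ee S\ee$ vanishes, which is \eqref{factor}.

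Applying H\"older's inequality to each variable in turn, we may replace every $\eta_j$ by $(\eta_j\boxminus\eta_j)^{\boxplus D}$, at the cost of raising the quantity to be bounded to the power $(2D)^s$. Let $\eps>0$ be small. By Lemma~\ref{poly}(ii), we may then restrict these measures to $\{\abs P\geq\delta^\eps\}$, with an error $K^{O(1)}\delta^{c\eps}$. Put $K_1=K\delta^{-\eps}$. Let $s_0$ be the number of factors required in the first case, and choose $s$ so that the product can be grouped as
\[
z'\,S_0\,z_1\,S_1\cdots z_{s_0}\,S_{s_0}\,z'' .
\]
Here each $z$ is a single variable and each $S_j$ is a product of $N$ variables. Fix the $S_j=L_jR_j$. By Cramer's rule, $L_j$, $R_j$ and $(\ee S_j\ee)^{-1}$ have norm at most $K_1^{O(1)}$. The phase is
\[
\xi'(b_1\cdots b_{s_0}),\qquad\text{where } b_j=R_{j-1}z_jL_j\in\B,\quad\xi'(b)=\xi(z'L_0\,b\,R_{s_0}z'').
\]
On $\B$, the map $z\mapsto R_{j-1}zL_j$ is left multiplication by $\ee S_{j-1}\ee$. So the $b_j$ are independent and $(K_1^{O(1)},\kappa)$-diffuse. Since $P(b_j)=P(S_{j-1})P(z_j)$, their inverses have norm at most $K_1^{O(1)}$.

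For $z'=u\ee$ and $z''=(\ee S_{s_0}\ee)^{-1}v$ one finds $\xi'(\ee)=\xi(u\ee v)$. As $\A=\A\ee\A$, the bilinear form $(z',z'')\mapsto\xi'(\ee)$ has norm at least $K_1^{-O(1)}\delta^{-1}$. By Lemma~\ref{poly}(i), outside a set of $(z',z'')$ of measure $K^{O(1)}\delta^{\kappa/4}$ we have $K_1^{-O(1)}\delta^{-1/2}\leq\norm{\xi'}\leq K_1^{O(1)}\delta^{-1}$. The first case then bounds the integral over the $b_j$ by $K_1^{O(1)}\delta^c$, with constants independent of $\eps$. We conclude by choosing $\eps$ small.\qed

\section{Non-concentration for random walks on perfect groups}\label{s:nc}

Until the end of Section~\ref{s:rat}, $\mu$ has a finite first moment and $G^\circ$ is perfect. We assume $G^\circ\neq\{1\}$, the theorems being elementary otherwise. Note that negligible sequences are stable under sums and under $(\tau_n)\mapsto(\sup_{k\geq cn}\tau_k)$.

\subsection{The algebra of the walk}
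Let $E_\Z$ be the $\Z$-span of $\Gamma^\circ$ and $\Delta_\Z$ the $\Z$-span of $\Gamma^\circ-1$. Let $E$ and $\Delta$ be their real spans, and $J$ the radical of $E$. The map $g\mapsto g-1$ is a morphism from $G^\circ$ to the vector group $\Delta/\Delta^2$, so
\[
\Delta^2=\Delta .
\]
An $E$-module $U$ is \emph{rational} if it comes with an $E_\Z$-stable lattice $U_\Z$. An example is $E^*$, with the action $(yf)(z)=f(zy)$.

Fix a set $F\subset\Gamma$ of representatives of $G/G^\circ$, containing $1$. For $\gamma,\beta\in F$, let $\eta_n^{\gamma,\beta}$ be the restriction to $\Gamma^\circ$ of the law of $\gamma^{-1}g_n\cdots g_1\beta$, and let $\eta_n$ be the sum of these measures. Then
\begin{equation}\label{semigroup}
\eta_{n+m}^{\gamma,\beta}=\sum_{\beta'\in F}\eta_n^{\gamma,\beta'}*\eta_m^{\beta',\beta}.
\end{equation}

Every simple $E$-module is a subquotient of $\R^d$. For $1\leq i\leq r$, let $\mathfrak a_i$ be the ideal of elements that kill all simple modules of exponent less than $\lambda_i$, and let $I_i=\mathfrak a_i^N$ for $N$ so large that the powers have stabilized. Set $I_0=0$, $I_{r+1}=E$, $\lambda_{r+1}=0$ and $\cc=\mathfrak a_r$. Then
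\[
I_1\subset\dots\subset I_r\subset\cc\subset\Delta,\qquad I_i^2=I_i .
\]
For $i\leq r$, a module is killed by $I_i$ if and only if all its simple subquotients have exponent less than $\lambda_i$. The group $G^\circ$ acts on the semisimple algebra $E/\cc$ through a compact group. All these ideals are defined over a number field.

For a vector $u$ in a module $U$ and an ideal $I$, write $\norm{Iu}=\sup\{\norm{yu}:y\in I,\norm y\leq1\}$, and put
\[
\abs u_n=\max_{1\leq i\leq r}e^{\lambda_in}\norm{I_iu},\qquad U_0=\{u\in U:I_ru=0\}.
\]
We have $\abs{yu}_n\ll\norm y\abs u_n$, $\abs u_{n+m}\leq e^{\lambda_1m}\abs u_n$ and $d(u,U_0)\ll e^{-\lambda_rn}\abs u_n$.

We use \emph{Liouville's inequality} in the following form. Let $T$ be a matrix of bounded size whose entries are integers of a fixed number field, with all conjugates bounded by $H\geq2$. Its nonzero minors are at least $H^{-C}$. Hence $\norm{Tu}\geq H^{-C}d(u,\ker T)$ for all $u$. Moreover, a rational vector with norm and denominator at most $H$ that is within $H^{-C}$ of the kernel or image of $T$ belongs to it.

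\begin{lem}\label{liou}
Let $U$ be a rational module. If $u\in U$ is rational and $I_ru=0$, then $\Delta u=0$. The same conclusion holds if $u$ has norm and denominator at most $H$ and $\norm{I_ru}\leq H^{-C}$, where $H\geq2$ and $C=C(U)$.
\end{lem}
\begin{proof}
On each $\Q$-simple subquotient of $Eu$, the image of $\Gamma^\circ$ is discrete and bounded. It is therefore finite, and trivial by connectedness. So a power of $\Delta$ kills $u$, and that power is $\Delta$. The second assertion follows from Liouville's inequality.
\end{proof}

In particular $r\geq1$.

\subsection{Escape from hyperplanes}
Let $\Lambda(\mu)$ be the group generated by all $g^{-1}g'$ with $g,g'\in\supp\mu^{*k}$ and $k\geq1$. Its Zariski closure is normal in $G$, and the quotient is topologically generated by one element. So this closure contains $G^\circ$. The same is true of some finitely generated subgroup $\Lambda_0\subset\Lambda(\mu)$. Indeed, choose $\Lambda_0$ whose closure has maximal dimension. Modulo the identity component of that closure, $\Lambda(\mu)$ is a torsion linear group, hence virtually abelian by Schur's theorem, and we use perfectness again. For any unitary representation $\pi$ of $\Gamma$,
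\begin{equation}\label{energy}
\norm u^2-\norm{\pi(\mu^{*k})u}^2=\frac12\iint\norm{\pi(g^{-1}g')u-u}^2\dd\mu^{*k}(g)\dd\mu^{*k}(g').
\end{equation}

\begin{lem}\label{escape}
There are $c_0,C>0$ such that, for $n\geq1$ and $M\geq2$, every $A\subset\Gamma^\circ\cap B(0,M)$ with $\eta_n(A)\geq Ce^{-c_0n}$ contains elements $y_0,y_1,\dots$ whose differences $y_l-y_0$, $l\geq1$, form a basis of $\Delta$. This basis generates a subgroup of index at most $M^C$ in $\Delta_\Z$, and any $u\in\Delta$ has coordinates at most $M^C\norm u$ in it.
\end{lem}
\begin{proof}
The last sentence is Cramer's rule. Suppose that $A-A$ does not span $\Delta$. Then $y\mapsto h(y-1)$ is constant on $A$ for some surjective morphism $h\colon\Delta_\Z\to\Z$. Let $\ell$ be a large prime. Modulo $\ell$, this is a non-constant affine function on the reduction of $G^\circ$, which is geometrically irreducible of bounded degree. So $A$ has $O(\ell^{\dim G-1})$ residues modulo $\ell$.

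As $G^\circ$ is perfect, two theorems apply to $\Lambda_0$. By Nori \cite{No}, its reduction $\Lambda_\ell$ has bounded index in $G(\mathbb F_\ell)$. By Salehi Golsefidy and Varj\'u \cite[Theorem~1]{SGV}, the Cayley graphs of the groups $\Lambda_\ell$ with respect to a fixed generating set are expanders. Let $N_\ell$ be the normal core of $\Lambda_\ell$ in the reduction $\Gamma_\ell$ of $\Gamma$, so that $\#N_\ell\gg\ell^{\dim G}$. We may take all generators of $\Lambda_0$ of the form $g^{-1}g'$ with $g,g'\in\supp\mu^{*k}$, for a single $k$. By \eqref{energy}, $\mu^{*k}$ has norm at most $1-c$ on the orthogonal complement of the $N_\ell$-invariant functions in $L^2(\Gamma_\ell)$, and it preserves this complement. An $N_\ell$-invariant probability measure has atoms of mass at most $1/\#N_\ell$. Therefore
\[
\eta_n(A)\ll\ell^{-1}+\ell^{\dim G}e^{-cn},
\]
and we choose $\ell$ of size $e^{c'n}$ with $c'$ small.
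\end{proof}

It follows that for every $f\in E^*$ and $t\in\R$,
\begin{equation}\label{smallball}
\eta_n\{y:\norm y\leq M,\ \abs{f(y)-t}<M^{-C}\norm{f|_\Delta}\}\ll e^{-c_0n}.
\end{equation}

\subsection{Regular elements}
Choose subspaces $E_i$ with $I_i=I_{i-1}\oplus E_i$ for $1\leq i\leq r+1$, and write $y=\sum y_i$ accordingly. For $f\in E^*$ we then have $\abs f_n\asymp\max_{i\leq r}e^{\lambda_in}\norm{f|_{E_i}}$. We call $y\in\Gamma^\circ$ \emph{$(\omega,n)$-regular} if
\[
\norm{y_i}\leq e^{(\lambda_i+\omega)n}\quad(1\leq i\leq r+1)\qquad\text{and}\qquad\norm y_S\geq e^{(\lambda(S)-\omega)n}
\]
for every simple module $S$, where $\norm y_S$ is the operator norm on $S$.

\begin{lem}\label{ld}
For every $\omega>0$, the $\eta_n$-measure of the set of elements that are not $(\omega,n)$-regular is negligible.
\end{lem}
\begin{proof}
The top exponent of a block triangular walk is the largest exponent of its diagonal blocks \cite{FK}. So the $G$-module induced from $E/I_{i-1}$ has top exponent at most $\lambda_i$. The module induced from a simple $S$ is a sum of simple $G$-modules. Each of them contains all conjugates of $S$, and so has exponent $\lambda(S)$. It is therefore enough to consider a $G$-module $U$ with top exponent $\lambda_U$, and to show that two events have negligible probability: $\norm{g_n\cdots g_1}_U\geq e^{(\lambda_U+\omega)n}$, and, when $U$ is simple and $u$ is a fixed unit vector, $\norm{g_n\cdots g_1u}\leq e^{(\lambda_U-\omega)n}$.

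Fix $k$ such that $\frac1k\int\log\norm g_U\dd\mu^{*k}$ is within $\omega/8$ of $\lambda_U$. In the simple case we require the same of $\frac1k\int\log\norm{gu}\dd\mu^{*k}$, uniformly over unit vectors $u$; this is possible by \cite[Theorem~4.28]{BQb}. Cut the product into blocks of length $k$. Each block contributes an increment: the logarithm of its norm in the first case, and the increase of $\log\norm{g_j\cdots g_1u}$ in the second. The increments are dominated in absolute value by the i.i.d.\ variables $Z=C\sum_{g_j\in\text{block}}\log(2\norm{g_j})$.

Choose $R$ with $\mathbb E[Z1_{Z>R}]\leq k\omega/8$. By Azuma's inequality, the sum of the increments with $Z\leq R$ is within $\omega n/2$ of $\lambda_Un$ outside an event of exponentially small probability. The others contribute at most $\sum Z1_{Z>R}$, and this exceeds $\omega n/4$ with negligible probability. According to the moment available, this last fact is the law of large numbers, the Baum--Katz theorem \cite{BK}, or Cram\'er's inequality. The last incomplete block is handled by Markov's inequality.
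\end{proof}

\begin{lem}\label{twosided}
If $y$ is $(\omega,n)$-regular, then for every $f\in E^*$,
\[
\abs f_n\ll e^{C\omega n}\,b,\qquad\text{where } b=\sup\{\abs{f(uyv)}:u,v\in\Delta,\ \norm u,\norm v\leq1\}.
\]
\end{lem}
\begin{proof}
Put $K=e^{\omega n}$. We bound $e^{\lambda_in}\norm{f|_{I_i}}$ by induction on $i\leq r$. Let $\bar I=I_i/I_{i-1}$, and let $\bar y$ be the class of $e^{-\lambda_in}y$ in $E/I_{i-1}$. It has norm $O(K)$, and norm at least $1/K$ on every simple module of exponent $\lambda_i$. So the ideal $\bar I\bar y\bar I$ has the same image as $\bar I$ modulo the radical. The quotient $\bar I/\bar I\bar y\bar I$ is then nilpotent and equal to its square, hence zero. Thus $u\otimes v\mapsto u\bar yv$ maps $\bar I\otimes\bar I$ onto $\bar I$. The infimum of its least singular value, over all $\bar y$ obeying the bounds above, is a positive semialgebraic function of $K$, and so is $\gg K^{-C}$.

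A unit vector $z\in I_i$ can therefore be written
\[
z=e^{-\lambda_in}\sum_tu_tyv_t+z',\qquad u_t,v_t\in I_i,\quad\sum_t\norm{u_t}\norm{v_t}\ll K^C,\quad z'\in I_{i-1}.
\]
Expanding $y=\sum y_j$, we see that $z'=\sum_{j<i}z_j'$ with $z_j'\in I_j$ of norm $\ll K^Ce^{(\lambda_j-\lambda_i)n}$. Hence $e^{\lambda_in}\abs{f(z)}\ll K^C\bigl(b+\max_{j<i}e^{\lambda_jn}\norm{f|_{I_j}}\bigr)$.
\end{proof}

\subsection{The rescaled walk}
Consider the algebra
\[
\A=\bigoplus_{i=1}^rI_i/I_{i-1},
\]
which satisfies $\A^2=\A$. We identify it with $E_1\oplus\dots\oplus E_r$ as a vector space, and define $\pi_n\colon E\to\A$ by $\pi_n(y)=\sum_{i\leq r}e^{-\lambda_in}y_i$.

\begin{prop}\label{nc}
There are $\kappa,C>0$ such that, for every $\omega\in(0,1)$, one can remove from $\eta_n^{\gamma,\beta}$ a part of negligible mass so that, for large $n$, what remains is carried by $(\omega,n)$-regular elements and has an image under $\pi_n$ that is $(e^{C\omega n},\kappa)$-diffuse at scale $e^{-n}$.
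\end{prop}
\begin{proof}
Let $k$ range over the multiples of $\lceil\omega n\rceil$ in $[0,n/4]$. For each $k$, cut the word $g_n\cdots g_1$ into three pieces of lengths $k$, $n-2k$, $k$. By \eqref{semigroup} this writes the random element of $\Gamma^\circ$ as $y'yy''$. We keep the words for which, for every $k$, all the nonempty pieces are regular with parameter $\omega$ and their own length. There are $O(1/\omega)$ values of $k$, so by Lemma~\ref{ld} the mass removed is negligible.

Let $\zeta\in\A^*$ be a unit form and $f=\zeta\circ\pi_n$, so that $\abs f_{n-2k}\gg e^{-2\lambda_1k}$. Fix $k>0$ and the middle piece $y$. By Lemma~\ref{twosided}, there is a unit $u\in\Delta$ such that $f(uy\,\cdot)$ has norm $\gg e^{-C\omega n-2\lambda_1k}$ on $\Delta$. The outer pieces have norm at most $e^{Ck}$. Apply \eqref{smallball} first to $y''$ with the form $f(uy\,\cdot)$, and then to $y'$ with the form $f(\cdot\,yy'')$. We find $C_1\geq4$, independent of $\omega$, such that for every $t\in\R$ the event
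\[
\abs{f(y'yy'')-t}\leq e^{-C_1(\omega n+k)}
\]
has measure $O(e^{-c_0k})$ among the words kept. Given $\rho\geq e^{-n}$, take the largest allowed $k$ for which the right-hand side is at least $\rho$. This gives the bound $e^{C\omega n}\rho^\kappa$ with $\kappa=\min(1,c_0/C_1)$. If there is no such $k>0$, that bound is trivial.
\end{proof}

\section{The large spectrum of the random walk}\label{s:spec}

\subsection{Decay near the origin}

\begin{prop}\label{window}
There is $\alpha\in(0,\lambda_r/2)$ with the following property. For every $\sigma>0$ there is $c>0$ such that, for large $n$, $\eta_n^{\gamma,\beta}$ is the sum of a measure of negligible mass and a measure $\eta'$ satisfying
\[
\abs{\hat\eta'(f)}\leq e^{-cn}\qquad\text{whenever }\norm f\leq e^{-\sigma n}\text{ and }e^{\sigma n}\leq\abs f_n\leq e^{\alpha n}.
\]
\end{prop}
\begin{proof}
Let $s$ be given by Theorem~\ref{decay} for $\A$ and $\kappa$. Let $\theta$ be the least of $1$ and the gaps $\lambda_i-\lambda_{i+1}$, $i\leq r$, and put $\alpha=\theta/(4s)$. Write $n=n_1+\dots+n_s$ with $\abs{n_j-n/s}\leq1$. By \eqref{semigroup}, $\eta_n^{\gamma,\beta}$ is a sum of boundedly many convolutions of $s$ measures. We obtain $\eta'$ by replacing each factor with the part kept in Proposition~\ref{nc}, for a small $\omega$.

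Let $\xi\in\A^*$ be equal to $e^{\lambda_in}f$ on each $E_i$, so that $\norm\xi\asymp\abs f_n$. We claim that if each $y^j$ is $(\omega,n_j)$-regular, then
\begin{equation}\label{approx}
f(y^1\cdots y^s)=\xi\bigl(\pi_{n_1}(y^1)\cdots\pi_{n_s}(y^s)\bigr)+O\bigl(e^{(\omega-\sigma)n}+e^{(\omega+\alpha-\theta/s)n}\bigr).
\end{equation}
Expand the product into the terms $y^1_{i_1}\cdots y^s_{i_s}$. Such a term lies in $I_i$, where $i=\min_ji_j$, and $\norm{f|_{I_i}}\ll e^{(\alpha-\lambda_i)n}$. If the indices are not all equal, its norm is $\ll e^{(\lambda_i+\omega-\theta/s)n}$, so it goes into the second error term. If they all equal $r+1$, it goes into the first. If they all equal $i\leq r$, its component in $E_i$ gives the $i$-th summand of the main term, and its component in $I_{i-1}$ goes into the second error term.

By \eqref{approx} and Theorem~\ref{decay}, $\abs{\hat\eta'(f)}$ is at most a constant times $e^{(C\omega-c\sigma)n}$ plus the error in \eqref{approx}. It remains to take $\omega$ small.
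\end{proof}

\subsection{Covering the large spectrum}
Let
\[
\Sigma_n(t)=\{f\in E^*:\max_{\gamma,\beta}\abs{\hat\eta_n^{\gamma,\beta}(f)}\geq t\},\qquad B_n=\{f\in E^*:\norm f\leq1,\ \abs f_n\leq1\}.
\]
The set $\Sigma_n(t)$ is periodic under the dual lattice $E_\Z^*$. Let $N_n(t)$ be the number of translates of $B_n+E_\Z^*$ needed to cover it. From \eqref{semigroup},
\begin{equation}\label{back}
f\in\Sigma_{n+m}(t)\quad\Longrightarrow\quad\eta_m\{y:yf\in\Sigma_n(t/2)\}\geq t/2 .
\end{equation}

\begin{prop}\label{cover}
For every $\eps>0$ there is a negligible sequence $(\tau_n)$ such that $N_n(\tau_n)\leq e^{\eps n}$ for large $n$.
\end{prop}
\begin{proof}
Let $\sigma>0$ be small. Below, $t$ exceeds a negligible sequence that depends on $\sigma$, and the constants $C$ do not depend on $\sigma$.

\smallskip\noindent\underline{First step: local sparseness.}
We claim that the part of $\Sigma_n(t)$ in any translate of
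\[
\Omega_n=\{f:\norm f\leq e^{C\sigma n},\ \abs f_n\leq\tfrac12e^{\alpha n}\}
\]
is covered by $e^{C\sigma n}t^{-2}$ translates of $B_n$. Subdividing the coordinate $f|_{E_{r+1}}$, we cut $\Omega_n$ into $e^{C\sigma n}$ pieces of diameter at most $e^{-\sigma n}$ for $\norm\cdot$. Fix $\gamma,\beta$, and let $\eta'$ be as in Proposition~\ref{window}. Suppose that $f_1,\dots,f_N$ lie in one piece, with $\abs{\hat\eta_n^{\gamma,\beta}(f_j)}\geq t$ and $\abs{f_j-f_k}_n\geq e^{\sigma n}$ for $j\neq k$. Then $\abs{\hat\eta'(f_j)}\geq t/2$, and Cauchy--Schwarz gives
\[
(Nt/2)^2\leq\sum_{j,k}\abs{\hat\eta'(f_j-f_k)}\leq N+N^2e^{-cn}.
\]
So $N\leq8t^{-2}$ once $t^2\geq8e^{-cn}$. The claim follows, because $\{\norm f\leq1,\ \abs f_n\leq e^{\sigma n}\}$ is covered by $e^{C\sigma n}$ translates of $B_n$.

\smallskip\noindent\underline{Second step: propagation.}
There is $\alpha'>0$, independent of $\sigma$, such that
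\begin{equation}\label{rec}
N_{n+m}(t)\leq e^{C\sigma n}t^{-3}N_n(t/2)\qquad\text{for }\alpha'n/3\leq m\leq\alpha'n .
\end{equation}
To see this, let $y$ be $(\sigma,m)$-regular. It has determinant $1$ on every module, so $y^{-1}$ has norm at most $e^{Cm}$ on $E^*$ and at most $e^{C\sigma m}$ on $(E^*)_0$. Points of $B_n$ are within $O(e^{-\lambda_rn})$ of $(E^*)_0$. Hence $y^{-1}B_n\subset\Omega_{n+m}$ if $\alpha'$ is small.

Now take a maximal subset $X\subset\Sigma_{n+m}(t)$ whose nonzero differences avoid $B_{n+m}+E_\Z^*$. By \eqref{back}, Lemma~\ref{ld} and Fubini's theorem, one regular $y$ sends $\gg t\,\#X$ points of $X$ into $\Sigma_n(t/2)$. Modulo $E_\Z^*$, these points lie in $N_n(t/2)$ translates of $\Omega_{n+m}$. By the first step each translate contains at most $e^{C\sigma n}t^{-2}$ of them, which proves \eqref{rec}.

\smallskip\noindent\underline{Conclusion.}
At time $n_0=\lceil\eps n\rceil$ we have the trivial bound $N_{n_0}\leq e^{Cn_0}$. We reach time $n$ after $k=O(\log(1/\eps))$ applications of \eqref{rec}. Taking $\sigma=\eps/k$ and $t\geq e^{-\sigma n}$ gives $N_n(t)\leq e^{C\eps n}$.
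\end{proof}

\section{From the large spectrum to rational points}\label{s:rat}

Adding a constant to a phase does not change the modulus of a Fourier coefficient, and the argument below detects a form $f$ only through its values on $\Delta\Delta$. We therefore introduce the space $\M$ of bilinear forms $\phi$ on $\Delta\times\Delta$ such that
\[
\phi(uy,u')=\phi(u,yu')\qquad\text{for all }y\in E.
\]
It is a rational module for the action $(y\phi)(u,u')=\phi(u,u'y)$, with $\M_\Z$ the lattice of forms that are integral on $\Delta_\Z\times\Delta_\Z$. Since $\Delta^2=\Delta$, the module $\M$ has no nonzero $G^\circ$-fixed vector. The formula $f^\natural(u,u')=f(uu')$ defines a morphism of modules $E^*\to\M$.

\subsection{Approximation at one time}

\begin{prop}\label{single}
For every $\eps>0$ there is a negligible sequence $(\tau_n)$ such that every $f\in\Sigma_n(\tau_n)$ satisfies
\[
f^\natural=z+\phi,\qquad z\in\tfrac1q\M_\Z,\qquad\max(q,\norm\phi,\abs\phi_n)\leq e^{\eps n}.
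\]
\end{prop}
\begin{proof}
We set $\tau_n=2$ for small $n$. Write $n=n'+m$ with $m=\lfloor\eps'n\rfloor$ and $\eps'$ small. Using Proposition~\ref{cover} and Lemma~\ref{ld}, choose $\tau_n\geq e^{-c_0m/3}$ so that $N_{n'}(\tau_n/2)\leq e^{c_0m/3}$ and $\eta_m\{\norm y>e^{Cm}\}\leq\tau_n/4$. By \eqref{back}, a single translate of $B_{n'}+E_\Z^*$ contains $yf$ for a set of $y\in B(0,e^{Cm})$ of measure at least $\frac14e^{-2c_0m/3}$. Lemma~\ref{escape} provides a basis $(u_l)$ of $\Delta$ with $u_lf\in E_\Z^*+2B_{n'}$. Extending by linearity, we get linear maps $R,\Phi\colon\Delta\to E^*$ and an integer $q\leq e^{Cm}$ with
\[
uf=R(u)+\Phi(u),\qquad R(\Delta_\Z)\subset\tfrac1qE_\Z^*,\qquad\norm{\Phi(u)},\ \abs{\Phi(u)}_n\leq e^{Cm}\norm u .
\]

Let $y$ and $u'$ run through fixed bases of $E_\Z$ and $\Delta_\Z$. The form
\[
y\Phi(u')-\Phi(yu')=R(yu')-yR(u')
\]
is rational, with norm and denominator at most $e^{Cm}$, and its products with unit vectors of $I_r$ have norm at most $e^{Cm-\lambda_rn}$. If $\eps'$ is small, Lemma~\ref{liou} shows that it vanishes on $\Delta$. Hence $\phi(u,u')=\Phi(u')(u)$ belongs to $\M$, and $f^\natural-\phi\in\frac1q\M_\Z$. Finally, $I_i=I_i\Delta$ and $\phi(u,yu')=\phi(uy,u')$. So $\norm{I_i\phi}\ll\sup_{\norm{u'}\leq1}\norm{I_i\Phi(u')}$, which gives $\abs\phi_n\leq e^{Cm}$.
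\end{proof}

\subsection{Descent along a trajectory}
The next statement is a more precise form of Theorem~\ref{main}.

\begin{thm}\label{precise}
For every $\eps>0$ there is a negligible sequence $\tau_m>0$ such that, if $n\geq m$ and $f\in\Sigma_n(\tau_m)$, then $f^\natural=z+\phi$ with
\[
z\in\tfrac1q\M_\Z,\qquad q\leq e^{\eps m},\qquad\norm\phi,\ \abs\phi_n\leq e^{\eps n},\qquad\eta_{n-m}\{y:\norm{y\phi}\leq e^{\eps m}\}\geq\tau_m/4 .
\]
If $G^\circ$ acts on $\M_0$ through a compact group, then moreover $\norm\phi\ll e^{\eps m}$.
\end{thm}
\begin{proof}
We may assume that $\eps$ is small and $m$ is large. Let $(\tau_k')$ be given by Proposition~\ref{single}, and put
\[
\tau_m=e^{-m}+2\sup_{k\geq m}\tau_k'+4\sum_{k>m}\mu\{\log\norm g>\eps k\}.
\]
This sequence is negligible. Suppose that $\abs{\hat\eta_n^{\gamma,\beta}(f)}\geq\tau_m$, and let $f^\natural=z+\phi$ be given by Proposition~\ref{single} at time $n$.

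Define $\beta_j\in F$ and $Y_j\in\Gamma^\circ$ by $g_j\cdots g_1\beta=\beta_jY_j$. The sequence $M_j=\hat\eta_{n-j}^{\gamma,\beta_j}(Y_jf)$ is a martingale bounded by $1$, and $\abs{M_0}\geq\tau_m$. Stop it the first time that $\abs{M_j}<\tau_m/2$. This shows that, with probability at least $\tau_m/2$, we have $\abs{M_j}\geq\tau_m/2$ for all $j\leq n-m$. With probability at least $\tau_m/4$, we have in addition $\norm{g_{n-k+1}}\leq e^{\eps k}$ for all $m<k\leq n$.

Fix such a trajectory. For $m\leq k\leq n$, Proposition~\ref{single} gives
\[
Y_{n-k}f^\natural=z_k+\phi_k,\qquad z_k\in\tfrac1{q_k}\M_\Z,\qquad\max(q_k,\norm{\phi_k},\abs{\phi_k}_k)\leq e^{\eps k},
\]
where we take $(z_n,\phi_n)=(z,\phi)$. The element $h_k=Y_{n-k+1}Y_{n-k}^{-1}$ has norm $O(e^{\eps k})$. So the vector
\[
z_{k-1}-h_kz_k=h_k\phi_k-\phi_{k-1}
\]
is rational, with norm and denominator $O(e^{2\eps k})$, and its products with unit vectors of $I_r$ are $O(e^{(2\eps-\lambda_r)k})$. By Lemma~\ref{liou} it is fixed by $G^\circ$, hence zero. Therefore $z_m=Y_{n-m}z$ and $\phi_m=Y_{n-m}\phi$. As $\Gamma^\circ$ preserves $\M_\Z$, the first assertion follows with $q=q_m$.

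For the second, let $\psi_k\in\M_0$ be the point nearest to $\phi_k$. Then $\norm{\psi_k-\phi_k}$ and $\norm{\psi_{k-1}-h_k\psi_k}$ are $O(e^{(2\eps-\lambda_r)k})$. Summing in an invariant norm on $\M_0$ gives $\norm{\psi_n}\ll\norm{\psi_m}+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $x\in[0,1]^d$. Put $f_\gamma(y)=a\gamma yx$, so that
\begin{equation}\label{sumgamma}
\widehat{\nu_n}(a)=\sum_{\gamma\in F}\hat\eta_n^{\gamma,1}(f_\gamma).
\end{equation}
After multiplying $\tau_m$ by $\#F$, we may apply Theorem~\ref{precise} to some $f_\gamma$, with $\eps$ small in terms of $\lambda$. Define a morphism of modules
\[
\iota\colon\R^d\to\M,\qquad\iota(v)(u,u')=a\gamma uu'v .
\]
Then $\iota x=z+\phi$. The matrix of $\iota$ has integer entries of size $O(\norm a)$. Its kernel is $W$, and $W_i=\{v:I_i\iota v=0\}$. By Liouville's inequality,
\begin{equation}\label{dist}
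d(v,W)\ll\norm a^C\norm{\iota v},\qquad d(v,W_i)\ll\norm a^C\norm{I_i\iota v}.
\end{equation}
Also, $\iota\Z^d$ has index $q_0\ll\norm a^C$ in $\M_\Z\cap\iota\R^d$.

The vector $z$ has norm and denominator $O(\norm ae^{\eps n})$, and is within $O(e^{(\eps-\lambda_r)n})$ of $\iota\R^d+\M_0$. If $\eps$ is small and the constant $C$ of the theorem is large, Liouville's inequality gives $z\in\iota\R^d+\M_0$. The class of $z$ in the rational module $\M/\iota\R^d$ is then killed by $I_r$, so $\Delta z\subset\iota\R^d$ by Lemma~\ref{liou}. For $g\in\Gamma^\circ$ we get $(g-1)z\in\iota(\frac1{qq_0}\Z^d)$. Hence $(g-1)\phi=\iota v$ for some $v\in gx-x+\frac1{qq_0}\Z^d$, and (i) follows from \eqref{dist}, with denominator $qq_0\leq e^m$.

The image of $G^\circ$ in $\GL(\M_0)$ is an extension of a compact group by a unipotent one. Under the hypothesis of (ii) it is therefore compact, and $\norm\phi\ll e^{\eps m}$. Moreover, $\M_0$ is then semisimple without fixed vector, so that $\psi\in\Delta\psi$ for all $\psi\in\M_0$. Write $z=\iota v'+\psi$ with $\psi\in\M_0$. From $\Delta\psi\subset\iota\R^d$ we deduce $z\in\iota\R^d$. Thus $\phi=\iota v$ for some $v\in x+\frac1{qq_0}\Z^d$, and (ii) follows from \eqref{dist}.
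\end{proof}

\subsection{The qualitative statement}
To treat all perfect groups, we must exclude unbounded orbits of subexponential growth. This requires a lemma on concentration functions, proved by a classical almost-invariance argument.

\begin{lem}\label{isom}
Let $G^\circ$ act algebraically by affine isometries on a Euclidean space $X$, without fixed point. For every bounded $\Omega\subset X$, we have $\sup_{s\in X}\eta_n\{y:ys\in\Omega\}\to0$.
\end{lem}
\begin{proof}
On the directions fixed by the linear part, $G^\circ$ acts by translations, hence trivially. So we may assume that the linear part fixes no nonzero vector. The group $\Gamma$ acts on $F\times X$, preserving the measure, by $g(\beta,s)=(\gamma,\gamma^{-1}g\beta s)$, where $\gamma$ represents $g\beta$. Let $\Omega'$ be the $1$-neighbourhood of $\Omega$, and
\[
u_n(\beta,s)=\sum_\gamma\eta_n^{\gamma,\beta}\{y:ys\in\Omega'\}.
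\]
If $\check\mu$ is the image of $\mu$ under inversion and $\pi$ is the representation on $L^2(F\times X)$, then $u_n=\pi(\check\mu^{*n})u_0$. The norms $\norm{u_n}_2$ decrease, so by \eqref{energy} we have $\norm{\pi(h)u_n-u_n}_2\to0$ for all $h\in\Lambda(\check\mu)$.

If the lemma fails, then along a subsequence $u_n\geq t>0$ on a unit ball $\{\beta\}\times B(s_n,1)$. We may assume that $s_n$ converges, or that it tends to infinity in a limiting direction. The group $\beta^{-1}\Lambda(\check\mu)\beta\cap G^\circ$ is Zariski dense in $G^\circ$. Its orbit of the limit point is therefore unbounded, and its orbit of the limit direction is infinite. In either case, for any $N$ there are $N$ fixed elements of $\Lambda(\check\mu)$ that send the ball to disjoint balls for large $n$. Then $\norm{u_0}_2^2\gg Nt^2$ for every $N$, which is absurd.
\end{proof}

Let $\cc^\perp\subset E^*$ be the space of forms vanishing on $\cc$. They are matrix coefficients of a compact quotient of $G^\circ$. The following is an analogue of Weyl's criterion for polynomial phases.

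\begin{prop}\label{weyl}
If $f\notin E_\Q^*+\cc^\perp$, then $\hat\eta_n^{\gamma,\beta}(f)\to0$ for all $\gamma,\beta\in F$.
\end{prop}
\begin{proof}
Suppose that $\hat\eta_n^{\gamma,\beta}(f)$ does not tend to zero. Apply Theorem~\ref{precise} with a fixed large $m$. For infinitely many $n$ we get $f^\natural=z_n+\phi_n$, where the $z_n$ have a common denominator and, for some constants $Q$ and $t>0$,
\begin{equation}\label{stay}
\norm{I_r\phi_n}\to0,\qquad\eta_{n-m}\{y:\norm{y\phi_n}\leq Q\}\geq t .
\end{equation}

\noindent\underline{First step: some $\phi_n$ is killed by $\cc=I_r+J$.}
Let $\M^k=\{\phi:J^k\phi=0\}$, a rational submodule. Let $k$ be minimal such that $\M^k$ contains infinitely many $\phi_n$, and keep only those $n$. We may assume $k\geq1$. The semisimple module $\M^k/\M^{k-1}$ is the direct sum of its image under $I_r$ and of a submodule with compact action. By \eqref{stay}, the component of $\phi_n$ in the former tends to zero and that in the latter is bounded. The differences $\phi_n-\phi_{n'}$ lie in a fixed lattice. So, along a subsequence, $\phi_n$ has a constant class $\bar\phi$ in this quotient, and $I_r\bar\phi=0$. If $k=1$ we are done.

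Suppose $k\geq2$, and work modulo $\M^{k-2}+I_r\M^{k-1}$. Let $U'$ be the image of $\M^{k-1}$, and let $U=U'+E\phi_n$, which does not depend on $n$. The group $G^\circ$ acts on $U'$ and on $U/U'=E\bar\phi$ through compact groups. For $y\in J$, the class of $y\phi_n$ in $\M^{k-1}/\M^{k-2}$ is independent of $n$, and so is killed by $I_r$. By minimality of $k$ it is nonzero for some $y$, and then its image in $U'$ is nonzero. Thus $JU\neq0$, and $U$ is not semisimple. Consequently, $G^\circ$ acts by conjugation on the affine space $X$ of linear sections $U/U'\to U$ isometrically and without fixed point.

By \eqref{semigroup}, $\eta_{n-m}\leq\eta_{n-m-l}*\eta_l$. So for $y$ in a set of $\eta_{n-m-l}$-measure $\gg t$, the set of $y'$ with $\norm{yy'\phi_n}\leq Q$ has $\eta_l$-measure $\gg t$. Fix $l$ large and discard a small set of $y'$ of large norm. Lemma~\ref{escape} then shows that, for these $y$, we have $\norm{yu\phi_n}\leq Q'\norm u$ for all $u\in E$, with $Q'$ independent of $n$. Fix a linear map $L\colon U/U'\to E$ with $L(\bar u)\bar\phi=\bar u$, and define $s_n\in X$ by $s_n(\bar u)=L(\bar u)\phi_n$. For the same $y$, the section $ys_ny^{-1}$ lies in a fixed bounded set. This contradicts Lemma~\ref{isom}.

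\smallskip\noindent\underline{Second step: return to $E^*$.}
We now have $f^\natural=z+\phi$ with $z$ rational and $\cc\phi=0$. Let $\ee\in\Delta$ lift the unit of the semisimple algebra $\Delta/\cc$. For $u,u',u''\in\Delta$ we have $u''\ee-u''\in\cc$, so
\[
\phi(u,u'u'')=\phi(u,u'u''\ee)=\phi(uu'u'',\ee).
\]
Since $\Delta^2=\Delta$, this means that $\phi(u,u')=\phi_0(uu')$ with $\phi_0=\phi(\cdot,\ee)$. Hence $f|_\Delta-\phi_0$ is rational and $\phi_0(\Delta\cc)=0$.

The same argument for the transposed walk gives $\phi_0'\in\Delta^*$ with $f|_\Delta-\phi_0'$ rational and $\phi_0'(\cc\Delta)=0$. The difference $\phi_0-\phi_0'$ is rational and vanishes on $I_r$, so it is zero by Lemma~\ref{liou}. Finally, any $y\in\cc$ is a sum of products $uu'$ of elements of $\Delta$, so $y-y\ee\in\Delta\cc$, while $y\ee\in\cc\Delta$. Thus $\phi_0$ vanishes on $\cc$, and $f\in E_\Q^*+\cc^\perp$.
\end{proof}

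\begin{proof}[Proof of Theorem~\ref{qual}]
Lift $x$ to $\R^d$. For $g\in\Gamma$, put $\Psi_a(g)=\chi(agx)$ if the form $y\mapsto agyx$ lies in $E_\Q^*+\cc^\perp$, and $\Psi_a(g)=0$ otherwise. The condition depends only on the coset $g\Gamma^\circ$, and $\Psi_a$ is an almost periodic function on $\Gamma$. By \eqref{sumgamma} and Proposition~\ref{weyl},
\[
\widehat{\nu_n}(a)=\int\Psi_a\dd\mu^{*n}+o(1).
\]
Ces\`aro averages of $\mu^{*n}$ equidistribute in every compactification of $\Gamma$. So the averages of $\widehat{\nu_n}(a)$ converge to the mean of $\Psi_a$. The limit measure is invariant because $\Psi_{ah}(g)=\Psi_a(hg)$.

Suppose that $\Gamma x$ is dense, so that the closure of $\Gamma^\circ x$ has nonempty interior. We show that $\Psi_a=0$ for $a\neq0$. If $\Psi_a(g)\neq0$, consider the equivariant rational map $T\colon\R^d\to E^*$ given by $T(v)(y)=agyv$. It sends the closure of $\Gamma^\circ x+\Z^d$ into countably many translates of $\cc^\perp$. Hence its image lies in $\cc^\perp$, and $ag\Delta=0$ by Lemma~\ref{liou}. The character $ag$ is then constant on $\Gamma^\circ x$, a contradiction. So $\nu_n$ converges to the Haar measure. The converse is clear.
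\end{proof}

\section{Random walks with infinite first moment}\label{s:heavy}

\subsection{Stiffness}
The idea is that, seen from the Poisson boundary, a $\mu$-stationary measure behaves like an invariant one. We may then exchange $\mu$ for a measure with light tails.

\begin{proof}[Proof of Theorem~\ref{stiff}]
Let $\nu$ be $\mu$-stationary. It is also stationary for the law of $g_1\cdots g_n$ at its first return to $G^\circ$, whose support generates $\Gamma^\circ$. By the maximum principle on $\Gamma/\Gamma^\circ$, it is enough to prove $\Gamma^\circ$-invariance. So we assume that $G$ is connected and that $\nu$ is ergodic.

The algebra $E$ is semisimple. Let $Z$ be its centre, let $V_0\subset\R^d$ be the sum of the simple submodules with compact action, and let $\ee_0\in Z$ be the projection onto $V_0$. Thus $\cc=(1-\ee_0)E$, and $\R^d$ is the direct sum of $\Delta\R^d$ and the space of fixed vectors. For a rational $Z$-submodule $U\subset\Delta\R^d$, let $T_U$ be the image of $\Q^d+V_0+U$ in $\T^d$. For $a\in\Z^d$, put $U_a=\{v\in\Delta\R^d:aZv=0\}$.

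\smallskip\noindent\underline{First step:} we prove that
\begin{equation}\label{key}
\abs{\hat\nu(a)}\leq\nu(T_{U_a}).
\end{equation}
Let $X_n=g_1\cdots g_n$. We use Furstenberg's martingale lemma \cite[Lemma~II.2.1]{BL}, which needs no moment. Almost surely there is a probability measure $\nu_\omega$ such that $X_ng\nu\to\nu_\omega$ for $g=1$ and for every $g$ in the semigroup $\Gamma^+$ generated by $\supp\mu$. Moreover $\mathbb E\,\nu_\omega=\nu$.

Fix such a trajectory. Let $\theta_n$ be the image of $\nu$ in the torus $E^*/E_\Z^*$ under the map $x\mapsto(y\mapsto aX_nyx)$, and let $\theta$ be a limit point of $(\theta_n)$. For every $g\in\Gamma^+$,
\[
\int\chi(f(g))\dd\theta(f)=\lim\widehat{X_ng\nu}(a)=\widehat{\nu_\omega}(a).
\]
Choose a probability measure $\mu_0$ with the same support as $\mu$ and a finite first moment. Integrate this identity against $\mu_0^{*k}$ and let $k\to\infty$. Proposition~\ref{weyl}, applied to $\mu_0$, gives
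\[
\abs{\widehat{\nu_\omega}(a)}\leq\theta(E_\Q^*+\cc^\perp).
\]

Now restrict forms to $Z$. Since $X_n$ commutes with $Z$, the image of $\theta$ is the image of $\nu_\omega$ under the map induced by $T\colon\R^d\to Z^*$, $T(v)(\zeta)=a\zeta v$. The set $E_\Q^*+\cc^\perp$ restricts into $Z_\Q^*+\ee_0Z^*$. As $Z$ is semisimple, there is a rational $Z$-linear map $T'$ with $TT'T=T$. It follows that
\[
T^{-1}(Z_\Q^*+\ee_0Z^*)\subset\Q^d+V_0+\ker T=\Q^d+V_0+U_a .
\]
Hence $\abs{\widehat{\nu_\omega}(a)}\leq\nu_\omega(T_{U_a})$, and \eqref{key} follows by taking expectations.

\smallskip\noindent\underline{Second step: conclusion.}
We claim that $T_U\cap T_{U'}=T_{U\cap U'}$. Indeed, project a rational vector of $V_0+U+U'$ to a rational $Z$-stable complement of $U+U'$. The result is a rational vector of $V_0$, hence is fixed. So two cosets $w+V_0+U$ and $w'+V_0+U'$, with $w,w'$ rational, have a common rational point if they meet. Applying $1-\ee_0$ shows that $(V_0+U)\cap(V_0+U')=V_0+(U\cap U')$, and the claim follows.

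Every $x\in\T^d$ therefore has a smallest $U(x)$ with $x\in T_{U(x)}$, and $U(gx)=gU(x)$. The image of $\nu$ under $x\mapsto U(x)$ is an ergodic stationary measure on a countable set, so it is carried by a finite orbit. Since $G$ is connected, $U(x)$ is almost surely equal to one invariant subspace $U$.

If $a$ does not vanish on $U$, then $U\not\subset U_a$, so $\nu(T_{U_a})=0$ and $\hat\nu(a)=0$ by \eqref{key}. Thus $\nu$ is invariant under translations by $U$, and is determined by its image in $\T^d/U$. That image is carried by $\Q^d+V_0$, which is a countable union of compact invariant sets on which $\Gamma$ acts equicontinuously. A stationary measure for an equicontinuous action is invariant. Hence $\nu$ is invariant.
\end{proof}

\subsection{Counterexamples}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, so that $\norm{A^{\pm L}}=\vartheta^{2L}\leq e^L$. The entries of $A^{\pm L}$ are Fibonacci numbers up to sign, so $\vartheta A^{\pm L}$ is within $O(\vartheta^{-2L})$ of an integer matrix. Hence, for all integer matrices $w,w'$,
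\begin{equation}\label{fib}
d(wA^{\pm L}w'x,0)\ll\norm w\norm{w'}\vartheta^{-2L}.
\end{equation}
Let $\mu_0$ be uniform on a finite symmetric generating set of $\SL_2(\Z)$, and consider
\[
\mu=\Bigl(1-\sum_kp_k\Bigr)\mu_0+\sum_{k\geq1}\frac{p_k}2\bigl(\delta_{A^{L_k}}+\delta_{A^{-L_k}}\bigr).
\]
We say that a step drawn from the $k$-th term has level $k$, and that one drawn from $\mu_0$ has level $0$. Put $S_k=\int\log\norm g\dd\mu_0+\sum_{j<k}p_jL_j$, and suppose that
\begin{equation}\label{cond}
n\sum_{j\geq k}p_j\leq\tfrac12,\qquad nS_k\leq\tfrac18L_k .
\end{equation}
By Markov's inequality, the following event has probability at least $np_k/4$: exactly one of the first $n$ steps has level $k$, all the others have lower level, and the product of their norms is at most $e^{L_k/2}$. By \eqref{fib}, for large $k$,
\begin{equation}\label{mass}
\nu_n\bigl(B(0,e^{-L_k/3})\bigr)\geq np_k/4 .
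\end{equation}

(i) Take $p_k=1/(4n_k)$ and $L_k=10^kn_k$, where $n_{k+1}\geq2n_k$. Since $\psi(t)=o(t)$, we can let $n_k$ grow so fast that $p_k\psi(2L_k\log\vartheta)\leq2^{-k}$, which gives the moment condition. For large $k$, \eqref{cond} holds for all $n\in[n_k/2,n_k]$, and the mass in \eqref{mass} is at least $1/32$. So the Ces\`aro averages have a limit point with an atom at $0$.

(ii) Take $L_k=2^k$ and $p_k=\frac14k^{-2}2^{-kp}$. The moment of order $p$ is finite and $S_k$ is bounded. So \eqref{cond} holds with some $n\asymp2^k$, and the mass in \eqref{mass} is $\gg n^{1-p}(\log n)^{-2}$. Integrating the Fej\'er kernel of degree $\lfloor n^p/2\rfloor$ against $\nu_n$ gives the lower bound.

(iii) We use a construction by records, in the spirit of \cite{FHTV}. The group preserves $\T^2\times\{\vartheta\}$ and has no fixed point there. The orbit of $o=(0,0,\vartheta)$ is $\vartheta\Z^2\times\{\vartheta\}$, and $\operatorname{diag}(A^L,1)$ sends each point of this orbit arbitrarily close to $o$ when $L$ is large. Let $h_1,\dots,h_{k_0}$ generate the group. For $k>k_0$, choose $h_k=\operatorname{diag}(A^{L_k},1)$ inductively so that
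\[
d(wh_kw'o,wo)\leq2^{-k}
\]
for all words $w,w'$ of length at most $k$ in $h_1,\dots,h_{k-1}$. Let $g_n=h_{K_n}$, where the $K_n$ are independent and $\mathbb P(K_n\geq k)=k^{-1/2}$.

The probability that the value $k$ occurs twice before any larger value is $O(k^{-2})$. The probability that $\max_{j\leq n}K_j<n$ is at most $e^{-\sqrt n}$. So almost surely, for large $n$, the maximum $k$ of $K_1,\dots,K_n$ is at least $n$ and is attained at a single time $T$. Then
\[
d(g_1\cdots g_no,\ g_1\cdots g_{T-1}o)\leq2^{-k}.
\]
Summing over successive records, we see that $g_1\cdots g_no$ converges almost surely to a point $\xi$. The law $\nu$ of $\xi$ is stationary, and the conditional law of $\xi$ given $g_1,\dots,g_n$ is $g_1\cdots g_n\nu$. If $\nu$ were invariant, $\xi$ would be independent of the sequence $(g_n)$ that determines it, and hence constant. It would then be a fixed point in $\T^2\times\{\vartheta\}$, which is impossible.
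\end{proof}

\end{document}
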